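\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bx}{\mathbin{\square}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Tight Bounds for Minor-Universality and Routing with Bounded Congestion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Benjamini, Kalifa and Tzalik asked whether their theorem on minors of the hypercube extends to $G\bx K_2$ for every connected vertex-transitive graph $G$. We show that, for every $n$-vertex graph $G$ and every large constant $c$, the product $G\bx K_c$ is as minor-universal as the uniform flows of $G$ predict, apart from a loss of $(\log n)^{O(1/c)}$, and that a loss of $(\log n)^{\Omega(1/c)}$ can occur. Hence a product of $G$ with a cube of bounded dimension is $\operatorname{tw}(G)/(\log n)^{1+\varepsilon}$-minor-universal, and is $n/(D(\log n)^\varepsilon)$-minor-universal if $G$ is vertex-transitive with diameter $D$. The main step shows that the flow relaxation of the undirected disjoint paths problem with congestion $c$ has integrality gap $(\log n)^{O(1/c)}$. This matches the lower bound of Andrews, Chuzhoy, Guruswami, Khanna, Talwar and Zhang up to the constant in the exponent.
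\end{abstract}

\section{Introduction}

A graph is \emph{$m$-minor-universal} if its minors include all graphs that have at most $m$ edges and no isolated vertex. It is natural to ask which feature of the host graph determines the largest such $m$. The question is well understood for expanders. Improving on Kleinberg and Rubinfeld \cite{KR}, Krivelevich and Nenadov showed that $n$-vertex graphs with constant expansion are $\Omega(n/\log n)$-minor-universal (see \cite{Kr19}, and also \cite{CN}). These bounds deteriorate quickly as the expansion decreases, and they do not give the right answer for the hypercube $Q_d$. There the lower bound is due to Benjamini, Kalifa and Tzalik \cite{BKT}, and the upper bound to Hogan, Michel, Scott, Tamitegama, Tan and Tsarev \cite{HMSTTT}.

\begin{theorem}[\cite{BKT,HMSTTT}]\label{thm:cube}
The largest $m$ for which $Q_d$ is $m$-minor-universal is $\Theta(2^d/d)$.
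\end{theorem}

The answer is the number of vertices divided by the diameter, which is the number of typical paths for which there is room. Benjamini, Kalifa and Tzalik \cite[Question 5]{BKT} asked whether $G\bx K_2$ is $\Omega(n/D)$-minor-universal for every connected vertex-transitive graph $G$ with $n$ vertices and diameter $D$. Here $\bx$ is the Cartesian product. Some second factor is needed to let paths cross, as toroidal grids show.

The same prediction can be made for every graph. A \emph{flow} is a non-negative weighting of paths, and its \emph{load} is the maximum, over all vertices, of the total weight of the paths containing that vertex. Call $w\colon V(G)\to\mathbb R_{\ge0}$, with total weight $W>0$, \emph{linked} if some flow of load at most $1$ sends $w(u)w(v)/W$ from $u$ to $v$ for every ordered pair $(u,v)$. (For $u=v$ we use the one-vertex path.) Let $\phi(G)$ be the largest total weight of a linked function. Flows of this kind were used by Marx \cite{Marx}, and by Curticapean, D\"oring, Neuen and Wang \cite{CDNW}, to embed graphs into large blow-ups of $G$. We determine how much is lost when only boundedly many copies of $G$ are available.

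\begin{theorem}\label{thm:main}
There are absolute constants $C,\delta>0$ such that the following hold.
\begin{enumerate}
\item[(i)] If $c\ge C$ and $n$ is sufficiently large in terms of $c$, then $G\bx K_c$ is $\phi(G)/(\log n)^{C/c}$-minor-universal for every $n$-vertex graph $G$.
\item[(ii)] For every $c\ge1$ there are $n$-vertex graphs $G$, with $n$ arbitrarily large, such that $G\bx K_c$ is not $\phi(G)/(\log n)^{\delta/c}$-minor-universal.
\end{enumerate}
\end{theorem}

If $G$ is connected and vertex-transitive, then uniformly random shortest paths show that $\phi(G)\ge n/(D+1)$. If $G$ has treewidth $k\ge2$, then $\phi(G)=\Omega(k/\log k)$ by \cite{FHL}; see \cite[Section 3]{Marx}. Since every clique is a minor of some cube, we obtain the following.

\begin{corollary}\label{cor}
For every $\varepsilon>0$ there is $c$ such that the following hold for all graphs $G$ whose order $n$ is sufficiently large.
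\begin{enumerate}
\item[(i)] If $G$ has treewidth $k\ge2$, then $G\bx Q_c$ is $\frac{k}{(\log k)(\log n)^\varepsilon}$-minor-universal.
\item[(ii)] If $G$ is connected and vertex-transitive with diameter $D$, then $G\bx Q_c$ is $\frac{n}{D(\log n)^\varepsilon}$-minor-universal.
\end{enumerate}
\end{corollary}

Both parts are best possible apart from the factor $(\log n)^\varepsilon$. For (ii) this follows from Theorem~\ref{thm:cube}. For (i), a cubic expander $G$ has treewidth $\Omega(n)$, while $G\bx Q_c$ has only $2^{O_c(n)}$ minors and there are $m^{\Omega(m)}$ graphs with $m$ edges. Part (ii) answers the question from \cite{BKT} only approximately. We do not settle its exact form, as the graphs in Theorem~\ref{thm:main}(ii) are not vertex-transitive. They do show that a positive answer cannot follow from the bound on $\phi$ alone.

Behind these results is a classical rounding problem. A family of paths or vertex sets has \emph{congestion} $c$ if no vertex belongs to more than $c$ of its members. To \emph{join} two vertex sets is to choose a path from one to the other. Given a flow between many pairs, how many of the pairs can be joined with congestion $c$?

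Randomised rounding \cite{RT} loses a factor $n^{O(1/c)}$. After work of Rao and Zhou \cite{RZ} and Andrews \cite{And}, Chuzhoy \cite{Chu} obtained a polylogarithmic loss with bounded congestion on edges. Chuzhoy and Li \cite{CL} reduced the congestion to two, and Chekuri and Ene \cite{CE} treated congestion on vertices. The loss in these theorems is a large fixed power of the logarithm of the number of pairs, and it does not improve as $c$ grows. In the other direction, Andrews, Chuzhoy, Guruswami, Khanna, Talwar and Zhang \cite{ACGKTZ} showed that a loss of $(\log n)^{\Omega(1/c)}$ is necessary for $c$ up to a small multiple of $\log\log n/\log\log\log n$. We prove that this is the true trade-off.

\begin{theorem}\label{thm:gap}
There is an absolute constant $C$ such that the following holds for large $n$ and $C\le c\le\frac{\log\log n}{\log\log\log n}$. Let $(S_i,T_i)$ be pairs of vertex sets in an $n$-vertex graph, and suppose that a flow of load at most $1$ sends $x_i\le1$ from $S_i$ to $T_i$ for all $i$ simultaneously. Then at least $(\log n)^{-C/c}\sum_ix_i$ of the pairs can be joined with congestion $c$.
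\end{theorem}

The version with load and congestion on edges follows by passing to the line graph. All our results are existential, and we make no claims about running times.

The idea of the proof is to sample paths from the flow and keep almost all of each path, cutting out only the stretches that are overloaded. The resulting gaps are so sparse that we can afford a polylogarithmic loss when bridging them. However, a path may have very many gaps, and every one of them must be bridged. Section~\ref{sec:local} does this when small sets expand. Section~\ref{sec:lower} reduces the general problem to that case, using two lemmas from Section~\ref{sec:linked}. Section~\ref{sec:upper} proves Theorem~\ref{thm:main}(ii).

\section{Linked weights}\label{sec:linked}

Logarithms are natural unless a base is shown. We write $\partial X$ for the set of edges leaving $X$, and shorten walks to paths without comment. A \emph{demand} prescribes an amount of flow for each pair of vertices. We use the following known results.

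\begin{enumerate}
\item[(F1)] \cite{AR,LLR} If a demand on $k\ge2$ vertices of a multigraph asks for at most $|\partial X|$ across every set $X$, then it is met by a flow putting weight $O(\log k)$ on each edge.
\item[(F2)] \cite{Rac} Every connected multigraph on at most $n$ vertices has a laminar family $\cX$ of vertex sets, with each vertex in $O(\log n)$ members, with the following property. A demand asking for at most $|\partial X|$ across every $X\in\cX$ asks for $O(\log^3n)|\partial X|$ across every set $X$.
\item[(F3)] \cite{CE} Given at most $k$ pairs of vertices, where $k\ge3$, and a flow of load at most $1$ sending $x_i\le1$ between the $i$th pair, at least $\sum_ix_i/(\log k)^{O(1)}$ pairs can be joined with congestion $O(1)$.
\item[(F4)] \cite{KS} If all cuts of a weighted graph on at most $n$ vertices have weight at least $\mu>0$, then for each integer $j\ge1$ at most $n^{2j}$ cuts have weight at most $j\mu$.
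\item[(F5)] (The local lemma; see \cite[Section 2]{HSS}.) Suppose that some bad events are determined by independent variables, and that each shares variables with at most $\Delta$ others and has probability at most $x(1-x)^\Delta$, where $0<x<1$. Then with positive probability none occurs. Conditioning on this increases the probability of an event that shares variables with $z$ bad events by a factor of at most $(1-x)^{-z}$.
\item[(F6)] Suppose that a graph has $s$ vertices, at least $3s$ edges and maximum degree at most $d$, and that any $k$ vertices, where $1\le k\le s/d^3$, span fewer than $2k$ edges. Then it is $s/(d\log s)^{O(1)}$-minor-universal. Indeed, it has a subgraph with at least $s/d^3$ vertices and expansion $d^{-O(1)}$ by \cite[Theorem 1]{Kr18}, and the main theorem of \cite{CN} applies to this subgraph.
\end{enumerate}

Let $w$ be linked, with total weight $W$. As in \cite{VB}, we can send both ends of a pair to a common random vertex with distribution $w/W$. This gives the following.
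\begin{quote}
$(*)$ If each vertex $v$ is an end of at most $w(v)$ units of a demand, then the demand is met by a flow of load at most $1$.
\end{quote}

Our first lemma splits the weight into connected groups. It uses local improvements in the spirit of \cite{FR}; see \cite{CKS} for related statements.

\begin{lemma}\label{lem:groups}
Let $w$ be linked in a connected graph $G$, with total weight $W\ge d\ge1$. Then $V(G)$ has a partition into at least $W/(5d)$ connected sets, each of weight between $d$ and $(4+\log_2W)d$.
\end{lemma}

\begin{proof}
Choose a partition into connected sets of weight at least $d$ with the largest possible number $t$ of parts. Subject to this, make the non-increasing sequence of weights lexicographically smallest.

In each part of weight at least $3d$, take a spanning tree. By maximality of $t$, each of its edges has exactly one side of weight less than $d$. So the tree has a \emph{centre} whose removal leaves subtrees of weight less than $d$, which we call \emph{twigs}. Every component $Q$ of the subgraph of $G$ induced by all twigs has weight less than $d$. Otherwise some connected union of twigs would have weight in $[d,2d)$, and could be made into an extra part.

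Let $t_j$ count the parts of weight at least $jd$. Fix $j\ge4$, and let $Z$ consist of the centres of the parts of weight at least $(j-1)d$. Consider a vertex $u$ of positive weight in a part of weight at least $jd$. Either $u\in Z$, or $u$ lies in a component $Q$ as above. In the second case, a neighbour of $Q$ outside $Q\cup Z$ would lie in a part of weight less than $(j-1)d$, and moving all of $Q$ into that part would improve the partition. So in both cases at least half of the flow from $u$ meets $Z$. Hence $t_{j-1}=|Z|\ge jd\,t_j/2\ge2t_j$.

It follows that $t_j\le2^{3-j}t$ for $j\ge3$. As $t\le W$, this gives the upper bound on the weights. It also gives $W\le d\sum_{j\ge0}t_j\le5dt$.
\end{proof}

Next we show that, at a polylogarithmic cost, groups can be joined in any pattern. Structures of this kind are known as crossbars \cite{Chu,CE}. We derive the form that we need from (F3).

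\begin{lemma}\label{lem:crossbar}
There is an absolute constant $C_1\ge3$ such that the following holds. Let $w$ be linked in a connected graph, with total weight $W\ge3$. Let $U_1,\dots,U_t$ be disjoint connected sets of weight at least $1$, where $t\le W/(C_1(\log W)^{C_1})$. If $H$ is a graph on $[t]$ with maximum degree $\Delta$, then the pairs $(U_i,U_j)$ with $ij\in E(H)$ can be joined with congestion $O(\Delta)$.
\end{lemma}

\begin{proof}
We may assume that $H$ is a matching, that $t\ge2$, and hence that $W$ is large. Apply Lemma~\ref{lem:groups} with $d=1$, call the parts \emph{small groups}, and choose a representative in each. A representative can spread one unit of flow over its small group in proportion to $w$. By $(*)$, a demand between representatives in which each is an end of at most one unit can therefore be met with load at most $2$. In particular, putting weight $1/4$ on each representative gives a linked function.

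Apply Lemma~\ref{lem:groups} to this function, with $d$ a sufficiently large constant power of $\log W$. We obtain $s\ge W/(100d)$ \emph{large groups}, each containing at least $d$ representatives. Form a random graph on the large groups with edge probability $d/(2s)$. With probability $1-o(1)$ it has maximum degree at most $d$ and at least $ds/5$ edges. The probability that it fails the sparsity condition in (F6) is at most
\[
\sum_{1\le k\le s/d^3}\Big(\frac{es}{k}\Big)^k\Big(\frac{ekd}{8s}\Big)^{2k}=o(1).
\]
Fix a graph with these properties, and give each edge its own two representatives in the corresponding large groups. By (F3) and the choice of $d$, at least $3s$ of these pairs can be joined with congestion $O(1)$. By (F6), the corresponding edges form a graph $F$ that is $W/(\log W)^{O(1)}$-minor-universal.

Choose $j$ with $t\le2^j<2t$. Every permutation of $\{0,1\}^j$ is a product of $2j-1$ permutations, each changing only one coordinate, where the sequence of coordinates is fixed in advance (see \cite[Lemma 2.1]{HMSTTT}). Take $2j$ copies of $\{0,1\}^j$ as layers. Make each $x$ adjacent, in the next layer, to $x$ and to $x$ with the relevant coordinate changed. In this Bene\v{s} network, any matching on the first layer can be joined with congestion $2$: follow the factors of the corresponding involution to the last layer, and then return without changing any coordinate. The network has $O(t\log t)$ edges, so it is a minor of $F$ if $C_1$ is large enough.

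For each of $t$ vertices in the first layer, choose a large group in its branch set, and a small group whose representative lies in that large group. This gives distinct small groups $P_1,\dots,P_t$ on which every matching can be joined with congestion $O(1)$. By $(*)$, a flow of load at most $2$ sends one unit from $U_i$ to $P_i$ for each $i$. By integrality of maximum flows, there is a permutation $\pi$ such that the pairs $(U_i,P_{\pi(i)})$ can be joined with congestion $2$. Combining these paths with those for the matching $\pi(H)$ proves the lemma.
\end{proof}

\section{Routing in local expanders}\label{sec:local}

In this section $n$ is large and $L$ is an integer with $(\log n)^{C_0}\le L\le n$. Here $C_0\ge4$ is an absolute constant, chosen so that the logarithmic factors in (F1)--(F3) are at most $L$ whenever $k\le n^2$. We fix a multigraph $J$ on at most $n$ vertices that is a \emph{local expander}, meaning that it has maximum degree at most $L$ and
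\begin{equation}\label{eq:local}
L|\partial X|\ge\min\{|X|,\ |V(J)\setminus X|,\ L^{1000}\}\qquad\text{for all }X\subseteq V(J).
\end{equation}
Let $\cX$ be given by (F2), and note that $|\cX|\le2n$. We call $X\in\cX$ \emph{large} if $|\partial X|\ge L^{999}$. A set $X$ \emph{splits} $R$ if both $R\cap X$ and $R\setminus X$ are non-empty.

The following lemma will bridge the gaps. Unlike (F3), it joins every pair.

\begin{lemma}\label{lem:bridge}
Let $A_1,B_1,A_2,B_2,\dots$ be a family of vertex sets in $J$ with congestion $L$, each of size at least $L^{130}$. Suppose that every large $X\in\cX$ splits at most $L^{-100}|\partial X|$ of the sets $A_i\cup B_i$. Then all pairs $(A_i,B_i)$ can be joined with congestion $O(1)$.
\end{lemma}

\begin{proof}
The plan is to find $L^{12}$ subgraphs with bounded overlap, each of which can join all pairs with congestion $2L^9$, and then to apply (F3) in one subgraph after another. Splitting a graph into sparse copies goes back to \cite{RZ}, the use of the local lemma in this setting to \cite{And}, and sparsifiers made of random walks appear in \cite{DGGP}. We may assume that there is at least one pair. There are at most $Ln$ pairs.

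\step{Colouring}
For each $s\le|V(J)|$, there is a partition of $V(J)$ into connected sets with sizes in $[s,Ls]$. To see this, root a spanning tree at a leaf, repeatedly cut off a minimal rooted subtree with at least $s$ vertices, and add any remainder to the last piece. Take one partition into \emph{cells}, with $s=L^{20}$, and another into \emph{districts}, with $s=L^{35}$.

Colour the cells independently and uniformly with $L^{12}$ colours. A set $S$ meets at least $|S|/L^{21}$ cells. So by Chernoff's bound we can fix a colouring in which every district contains every colour, and every $A_i$ and $B_i$ has at least $L^{96}$ vertices of every colour.

Fix a colour, and let $T$ be the set of vertices with that colour. Choose $a_i\in A_i\cap T$ and $b_i\in B_i\cap T$ uniformly at random. Each vertex is chosen at most $L^{-95}$ times in expectation. Thus each $X\in\cX$ splits at most $L^{-94}|\partial X|$ of the pairs $\{a_i,b_i\}$ in expectation: this follows from the hypothesis if $X$ is large, and from \eqref{eq:local} otherwise. By (F2),
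\begin{equation}\label{eq:light}
\sum_i\mathbb P(X\text{ splits }\{a_i,b_i\})\le L^{-93}|\partial X|\qquad\text{for all }X\subseteq V(J).
\end{equation}

\step{Random walks}
For each $u\in T$ and each edge at $u$, start an independent walk along that edge, and continue it as a simple random walk until it is back in $T$. The expected total number of visits to $v\notin T$ is $\deg v$, since the degrees are the unique solution of the linear equations for these expectations. It follows that each $v\in T$ is the last vertex of $\deg v$ walks in expectation. So with high probability every vertex lies on at most $4L$ of the walks.

Write $\cE(g)=\sum_{uv\in E(J)}(g(u)-g(v))^2$, and root each district at a vertex of $T$. If $g$ vanishes on $T$, then Cauchy--Schwarz along paths to the roots gives $\sum_v\deg(v)g(v)^2\le L^{73}\cE(g)$. Hence the walk killed on $T$ has spectral radius at most $1-L^{-73}$, and survives $t$ steps with probability at most $\sqrt{Ln}\,(1-L^{-73})^t$. So with high probability every walk has at most $L^{74}$ vertices.

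Let $\cA$ be a non-empty proper subset of the cells in $T$. Let $h(v)$ be the probability that a random walk from $v$ first meets $T$ in a cell of $\cA$, and put $X=\{v:h(v)>1/2\}$. Then $X\cap T=\bigcup\cA$. Replacing $\cA$ by its complement if necessary, we assume that $|X|\le|V(J)|/2$. Since $h$ is harmonic outside $T$,
\[
\cE(h)=\sum_{u\in X\cap T}\ \sum_{uv\in E(J)}(1-h(v)).
\]
This and the same identity for $1-h$ show that the number $Z(\cA)$ of walks with exactly one end in $\bigcup\cA$ has mean $2\cE(h)$. We claim that
\begin{equation}\label{eq:energy}
\cE(h)\ge L^{-74}|\partial X|\qquad\text{and}\qquad\cE(h)\ge L^{16}.
\end{equation}

For each $uv\in\partial X$ with $u\in X$, take this edge together with a path from $u$ to the root inside its district. This connected subgraph has at most $L^{36}$ edges, and $h$ varies by at least $1/2$ on it. So its edges contribute at least $L^{-36}/4$ to $\cE(h)$. Each edge lies in at most $L^{37}+1$ such subgraphs, which gives the first inequality.

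If $|X|>L^{1000}$, then the second inequality follows from the first and \eqref{eq:local}. Otherwise let $g=\max\{h-1/2,0\}$. Applying \eqref{eq:local} to the level sets of $g^2$ gives
\[
\sum_vg(v)^2\le L\sum_{uv\in E(J)}|g(u)^2-g(v)^2|\le L\Big(2L\,\cE(h)\sum_vg(v)^2\Big)^{1/2}.
\]
As $g=1/2$ on a whole cell, we get $\cE(h)\ge L^{17}/8$. This proves \eqref{eq:energy}.

The means $2\cE(h)$ are the cut weights of a weighted graph on the cells in $T$. By (F4) and \eqref{eq:energy}, the sum of $\exp(-L^{-15}\cE(h)/10)$ over all cuts is at most
\begin{equation}\label{eq:union}
\sum_{j\ge1}n^{2j+2}e^{-jL/10}\le e^{-L/20}.
\end{equation}
In particular, Chernoff's bound shows that with high probability $Z(\cA)\ge\cE(h)$ for every $\cA$. All failure probabilities above are $e^{-\Omega(L)}$, so we can fix walks with these properties for all colours at once.

\step{Thinning}
Keep each walk independently with probability $p=L^{-15}$. The bad event at a vertex is that it lies on at least $100$ kept walks. Each vertex lies on at most $4L^{13}$ walks in total. So a bad event has probability at most $(4L^{-2})^{100}$, and shares variables with at most $4L^{87}$ others. Apply (F5) with $x=L^{-100}$, and condition on there being no bad event. This multiplies the probability of an event determined by $z$ walks by at most $\exp(L^{-25}z)$.

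The conditional probability that fewer than $pZ(\cA)/2$ of the walks counted by $Z(\cA)$ are kept is therefore at most $\exp(-pZ(\cA)/10)$. Each cell meets at most $4L^{22}$ walks of its own colour, so the conditional probability that more than $L^8$ of them are kept is at most $e^{-L}$. By \eqref{eq:union}, we can fix an outcome in which none of these events occurs.

For each colour $q$, let $J_q$ be the subgraph of $J$ formed by the cells and kept walks of colour $q$. Each vertex lies in at most $100$ of the graphs $J_q$. Let $\Gamma_q$ be the multigraph with these cells as vertices and these walks as edges, ignoring loops. It has maximum degree at most $L^8$. By \eqref{eq:energy}, the cut defined by $\cA$ has at least $L^{-90}|\partial X|$ edges, where $X$ is the set associated with $\cA$ above.

\step{Routing}
By \eqref{eq:light} and (F1), the expected demand between the cells containing $a_i$ and $b_i$, summed over $i$, is met in $\Gamma_q$ with weight at most $1$ on each edge. Independently for each $i$, sample the ends $a_i,b_i$ and then a path from this flow. With high probability each edge of $\Gamma_q$ is used at most $L$ times and each cell contains at most $L$ ends. So all pairs can be joined in $J_q$ with congestion $2L^9$.

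Now take the colours in turn. For colour $q$, give weight $1/(2L^9)$ to the path in $J_q$ of each pair that has not yet been joined. By (F3), we can join at least an $L^{-11}$ fraction of these pairs in $J_q$ with congestion $O(1)$. After all $L^{12}$ colours, at most $Lne^{-L}<1$ pairs remain. Since the graphs $J_q$ have bounded overlap, the total congestion is $O(1)$.
\end{proof}

We can now round a flow in $J$ while losing almost nothing.

\begin{lemma}\label{lem:round}
Let $N\le L$ and $c\ge2$ be positive integers, and let $0<\varepsilon\le1/4$ satisfy $(2\varepsilon)^{c-1}\le L^{-300}$. Let $\cP$ be a family of paths in $J$ with congestion $\varepsilon N$, divided into classes of size at most $N$. Independently for each class, choose at most one of its paths, each with probability $1/N$. Then the largest number of chosen paths whose ends can be joined with congestion $O(c)$ has expectation at least $(1-1/L)|\cP|/N$.
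\end{lemma}

\begin{proof}
We would like to delete the overloaded stretches and apply Lemma~\ref{lem:bridge}. The obstacle is that a few paths running together along a cut could overload all of it. So we first shortcut every path that spends too long near a member of $\cX$. We may assume that $c\le L/4$, since otherwise the chosen paths themselves have congestion $O(c)$.

\step{Blocks}
Divide each path of $\cP$ into \emph{blocks}. These are subpaths with between $L^{130}$ and $2L^{130}$ vertices, where neighbouring blocks share an end. A path that is too short for this is a single block. Let $R(v)$ be the set of vertices within distance $4L^{130}$ of $v$ along some path of $\cP$ through $v$. Thus $|R(v)|\le L^{132}$, and $R(v)$ contains each block through $v$ together with its neighbouring blocks. For a block $B$, let $R(B)=\bigcup_{v\in B}R(v)$.

Say that $v$ is \emph{near} $X\in\cX$ if $X$ splits $R(v)$, and that $B$ is \emph{near} $X$ if it contains such a vertex. The latter is equivalent to $X$ splitting $R(B)$. A vertex near $X$ is within distance $4L^{130}$ of an edge of $\partial X$ along a path of $\cP$. Hence at most $L^{132}|\partial X|$ vertices and $2L^{133}|\partial X|$ blocks are near $X$. Also, each block $B$ is near at most $L|R(B)|\le2L^{263}$ members of $\cX$.

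\step{Shortcuts}
Let $M=L^{500}$. Independently for each chosen path, start with its sequence of blocks and consider each $X\in\cX$ in turn. If more than $2M$ of the remaining blocks are near $X$, pick one of the first $M$ of them and one of the last $M$ uniformly at random. \emph{Mark} these two blocks, and delete all blocks strictly between them.

Call the final sequence an \emph{itinerary}. It contains the first and last block of the path, and has at most $2M$ blocks near each $X\in\cX$. Any two consecutive blocks in it are either neighbours on the path, or are both marked and near a common member of $\cX$. Each block is marked with probability at most $2L^{263}/M$. Call a vertex \emph{overloaded} if it lies in at least $c$ itineraries.

We claim that, with probability at least $1-e^{-L/2}$, the following holds for every large $X\in\cX$:
\begin{quote}
$(\dagger)$ at most $L^{-103}|\partial X|$ marked blocks of itineraries, and at most $L^{-103}|\partial X|$ overloaded vertices, are near $X$.
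\end{quote}
Reveal the itineraries one class at a time. If $Z_i\in[0,H]$ is determined by the first $i$ classes, and $\mu_i$ is its mean conditional on the earlier classes, then $\exp(\sum_{i\le t}(Z_i-2\mu_i)/H)$ is a supermartingale. Hence
\begin{equation}\label{eq:mart}
\mathbb P\Big(\sum_iZ_i>2\sum_i\mu_i+HL\Big)\le e^{-L}.
\end{equation}
The expected number of marked blocks near $X$ is at most $4L^{-104}|\partial X|$. So \eqref{eq:mart} with $H=2M$ gives the first half of $(\dagger)$.

For the second half, let $Y_j$ count the vertices near $X$ that lie in at least $j$ itineraries. Fix $0\le j<c$, and let $Z_i$ count the vertices near $X$ that lie in the $i$th itinerary and in exactly $j$ earlier ones. Then $\sum_iZ_i=Y_{j+1}$ and $Z_i\le4L^{630}$. For each vertex, the probabilities of lying in the various itineraries sum to at most $\varepsilon$. The itineraries are independent, so $\sum_i\mu_i\le\varepsilon Y_j$. By \eqref{eq:mart}, we have $Y_{j+1}\le2\varepsilon Y_j+4L^{631}$ except with probability $e^{-L}$. Iterating gives
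\[
Y_c\le(2\varepsilon)^cL^{132}|\partial X|+8L^{631}\le L^{-103}|\partial X|.
\]
A union bound over $X$ and $j$ proves the claim.

\step{Gaps}
Abandon each itinerary whose first or last block contains an overloaded vertex. Given that a path is chosen, it is abandoned with probability at most $4L^{130}\varepsilon^{c-1}\le L^{-2}$. It suffices to join the ends of all other chosen paths whenever $(\dagger)$ holds for every large $X$, because
\[
(1-L^{-2})|\cP|/N-e^{-L/2}|\cP|\ge(1-1/L)|\cP|/N.
\]

From the remaining itineraries, delete all blocks that contain an overloaded vertex. A \emph{gap} is a pair $(A,B)$ of consecutive surviving blocks that are not neighbours on their path. The blocks occurring in gaps have at least $L^{130}$ vertices and, counted with multiplicity, have congestion $4c\le L$.

Suppose that a large $X\in\cX$ splits $A\cup B$ for a gap $(A,B)$. Let $A=B_0,B_1,\dots,B_t=B$ be the corresponding stretch of the itinerary. Then $X$ splits $B_j\cup B_{j+1}$ for some $j$. If these two blocks are neighbours on the path, then one of them was deleted. It contains an overloaded vertex $v$, and $v$ is near $X$ because $R(v)\supseteq B_j\cup B_{j+1}$.

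Otherwise both blocks are marked, and some $X_0\in\cX$ splits both $R(B_j)$ and $R(B_{j+1})$. If $X$ split neither of these sets, it would contain one and be disjoint from the other. Then $X\cap X_0$, $X\setminus X_0$ and $X_0\setminus X$ would all be non-empty, contradicting laminarity. So one of the two marked blocks is near $X$.

In this way an overloaded vertex accounts for at most $2L$ gaps, and a marked block for at most two. By $(\dagger)$, the set $X$ splits $A\cup B$ for at most $L^{-100}|\partial X|$ gaps. So Lemma~\ref{lem:bridge} joins all gaps with congestion $O(1)$. The surviving blocks of an itinerary and the paths across its gaps form a connected set containing both ends of the original path, and these sets have congestion $c+O(1)$.
\end{proof}

\section{Proof of lower bound}\label{sec:lower}

We now remove the assumption of local expansion. Theorem~\ref{thm:gap} follows from the next result by taking $a=1$, scaling the flow by $\eta$, and doubling $C$.

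\begin{theorem}\label{thm:round}
For every $a\ge1$ there is $C$ such that the following holds for large $n$ and $C\le c\le\frac{\log\log n}{\log\log\log n}$. Let $G$ have at most $n$ vertices, and suppose that a flow of load at most $\eta=(\log n)^{-C/c}$ sends $x_i\le1$ from $S_i$ to $T_i$ for all $i$ simultaneously. Then at least $(1-(\log n)^{-a})\sum_ix_i$ of the pairs $(S_i,T_i)$ can be joined with congestion $c$.
\end{theorem}

\begin{proof}
We will cut the graph into well-connected clusters with polylogarithmic boundary, following the decomposition methods of \cite{CKS,And,Chu}, and replace each cluster by a small expander. Since the boundaries are so small, Lemma~\ref{lem:crossbar} lets us do this at the cost of a power of $\log\log n$. Put
\[
\lambda=\log n,\quad N=\lceil\lambda^{2a+4}\rceil,\quad\Delta=2\eta N,\quad\beta=\lambda^{-a-3},\quad L=\lceil N^{C_0}\rceil,\quad b=L^{1000}.
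\]
Note that $\lambda^{-1}\le\eta\le(\log\log n)^{-C}$ and $\log b=O_a(\log\log n)$. We may assume that $x=\sum_ix_i\ge1$.

\step{Removing sparse cuts}
For each $i$, take $N$ independent samples from the $i$th flow, where a sample is empty with probability $1-x_i$. The resulting paths form the $i$th class. By Chernoff's bound, we can fix an outcome $\cP$ with congestion $\Delta$ and at least $(1-\lambda^{-a-1})Nx$ paths. Let $F$ be the multigraph on $V(G)$ with one edge for each use of an edge by a path of $\cP$. Let $\tau(X)$ count the ends of paths in $X$, where every path has two ends.

Start with $V(G)$ as a single part. Whenever a part can be divided into non-empty sets $X,Y$ with $e_F(X,Y)\le\beta\min\{\tau(X),\tau(Y)\}$, divide it, delete the paths meeting both sides, and update $F$ and $\tau$. Pay for these paths by charging $\beta$ to each end on the lighter side. Each end is charged $O(\lambda)$ times, so we lose at most a $\lambda^{-a-1}$ fraction of the paths.

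For now, restrict $F$ and $\cP$ to one final part that contains a path. Then $F$ is connected and, writing $\overline X$ for the complement in this part,
\begin{equation}\label{eq:ends}
|\partial X|\ge\beta\min\{\tau(X),\tau(\overline X)\}\qquad\text{for all }X.
\end{equation}

\step{Clusters}
For $v\in X$, let $w_X(v)$ be $\tau(v)$ plus the number of edges from $v$ to $\overline X$. The total weight is $\omega(X)=\tau(X)+|\partial X|$, which is at least $1$ for non-empty $X$. Call $X$ \emph{good} if $\omega(X)\le b$ and every partition $X=Y\cup Z$ satisfies
\[
e_F(Y,Z)\ge\frac{\min\{w_X(Y),w_X(Z)\}}{10\log b}.
\]
Single vertices are good, and good sets are connected.

Every $X$ with $\omega(X)\le b$ can be partitioned into good sets whose values of $\omega$ sum to at most $2\omega(X)$. To see this, repeatedly split along violating partitions, and give a set $U$ the potential $\omega(U)(1+\log\omega(U)/\log b)$. Suppose that $U$ is split into $Y$ and $Z$, where $y=w_U(Y)\le w_U(Z)$ and $e=e_F(Y,Z)<y/(10\log b)$. Then $\omega(Y)=y+e\le2\omega(U)/3$, $\omega(Z)\le\omega(U)$ and $\omega(Y)+\omega(Z)=\omega(U)+2e$. So the total potential changes by at most $4e-y\log(3/2)/\log b\le0$, which proves the assertion.

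Partition $V(F)$ into good sets, called \emph{clusters}, so as to minimise the sum of their values of $\omega$. For a union $X$ of clusters, let $\operatorname{vol}X$ be this sum over the clusters in $X$. By minimality, $\operatorname{vol}X\le2\omega(X)$ whenever $\omega(X)\le b$. If $\tau(X)\le\tau(\overline X)$, then $\omega(X)\le2|\partial X|/\beta$ by \eqref{eq:ends}. Hence every union $X$ of clusters satisfies
\begin{equation}\label{eq:clusters}
4|\partial X|/\beta\ge\min\{\operatorname{vol}X,\ \operatorname{vol}\overline X,\ b\}.
\end{equation}

\step{The local expander}
Let $U$ be a cluster. The demand $w_U(u)w_U(v)/\omega(U)$ involves at most $b$ vertices. By goodness and (F1), it is met in $F[U]$ with weight $O(\log^2b)$ on each edge. As $\deg_F(v)+\tau(v)\le2\Delta$ for every $v$, dividing $w_U$ by a suitable constant multiple of $\Delta\log^2b$ gives a linked function in $F[U]$. Its total weight is at most $b$.

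Let $d=C_1(\log b)^{C_1}$. If this total weight is less than $2d$, treat $U$ as a single \emph{group}. Otherwise, partition $U$ into groups using Lemma~\ref{lem:groups} with this $d$. In both cases each group has $w_U$-weight between $1$ and $\Delta(\log b)^{O(1)}$, so there are at most $\omega(U)$ groups. Choose a graph $H_U$ on these groups with maximum degree $O(1)$ and edge expansion $\Omega(1)$. By the choice of $d$ and Lemma~\ref{lem:crossbar}, its edges can be represented by paths in $F[U]$ with congestion $O(1)$.

Let $J$ be the multigraph on all groups whose edges are those of the graphs $H_U$, together with the edges of $F$ between different clusters. Its maximum degree is at most $\Delta(\log b)^{O(1)}\le N$, provided that $C$ is large. Given $X\subseteq V(J)$, let $X'$ be the union of the clusters that have most of their groups in $X$. Expansion of the graphs $H_U$ gives $|X\mathbin\triangle X'|=O(|\partial_JX|)$, and so $|\partial X'|=O(N|\partial_JX|)$. Applying \eqref{eq:clusters} to $X'$, we obtain
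\[
\min\{|X|,\ |V(J)\setminus X|,\ b\}=O(N/\beta)\,|\partial_JX|\le L|\partial_JX|.
\]
Thus $J$ is a local expander.

\step{Transferring paths}
Consider the maximal subpaths of members of $\cP$ inside a cluster $U$. Their ends are counted by $w_U$, so each group contains at most $\Delta(\log b)^{O(1)}$ ends. The graph $H_U$ is a bounded-degree expander on at most $b$ vertices. By (F1), independent sampling and Chernoff's bound, we can replace these subpaths by paths in $H_U$ between the corresponding groups, with congestion $\Delta(\log b)^{O(1)}$. For large $C$, this turns $\cP$ into a family of paths in $J$ with congestion $\varepsilon N$, where $\varepsilon=\sqrt\eta/2$.

Conversely, a path in $J$ gives a connected set in $G$, made of its groups and the paths representing its edges. If the paths in $J$ have congestion $c'$, then these sets have congestion $O(c')$.

Let $c'=\lceil\delta_0c\rceil+1$, where $\delta_0$ is a small absolute constant. Then $(2\varepsilon)^{c'-1}\le\lambda^{-\delta_0C/2}\le L^{-300}$ if $C$ is large in terms of $a$. Now return to all parts together, and independently choose at most one path from each class, each with probability $1/N$. Lemma~\ref{lem:round} applies in each part, and the parts are disjoint. So for some outcome we can join at least
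\[
(1-1/L)(1-\lambda^{-a-1})^2x\ge(1-\lambda^{-a})x
\]
distinct pairs in $G$ with congestion $O(c')$. This congestion is at most $c$ when $\delta_0$ is small and $C$ is large.
\end{proof}

To build a minor we need a path for every edge. Theorem~\ref{thm:round} misses so few edges that Lemma~\ref{lem:crossbar} can supply the rest.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $w$ be linked with total weight $W=\phi(G)\le n$, and work in the component containing its support. Take $\eta=(\log n)^{-O(1/c)}$ from Theorem~\ref{thm:round}, applied with $a=C_1+1$ and congestion $\lfloor c/8\rfloor$. It suffices to embed every graph $H$ with $1\le m\le\eta W/30$ edges and no isolated vertex. Replacing each vertex $v$ by a path on $\deg v$ vertices shows that $H$ is a minor of a graph $H'$ with $2m$ vertices and maximum degree at most $3$.

Lemma~\ref{lem:groups} with $d=3/\eta$ provides disjoint connected sets $U_v$ of weight at least $3/\eta$, one for each $v\in V(H')$. For each edge $uv$, ask for one unit of flow between $U_u$ and $U_v$, with ends distributed in proportion to $w$. By $(*)$, this demand is met with load at most $\eta$. So Theorem~\ref{thm:round} joins all but $3m(\log n)^{-a}$ of the pairs. The remaining pairs involve at most $W/(C_1(\log W)^{C_1})$ of the sets $U_v$, and Lemma~\ref{lem:crossbar} joins them too. For large $c$, the total congestion is at most $c/4$.

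Label the vertices of $K_c$ by $0,\dots,c-1$, and place the sets $U_v$ in layer $0$ of $G\bx K_c$. The edges of our paths form a multigraph with maximum degree at most $c/2$, so they can be properly coloured with $1,\dots,c-1$. Put each edge in the layer given by its colour. Use edges of $K_c$ to connect consecutive edges of each path, and to connect its ends to layer $0$. The resulting paths are disjoint outside layer $0$, and meet that layer only at their ends. Thus $H'$, and hence $H$, is a minor of $G\bx K_c$.
\end{proof}

\section{Tight upper bound}\label{sec:upper}

As in \cite{HMSTTT}, the graph that fails to embed is a cubic expander, many of whose edges must be represented by paths with distant ends. Our host is built from long paths glued together at random, as are the examples in \cite{ACGKTZ}. We lay these paths along straight lines in a high-dimensional torus. This provides a uniform flow, while forcing any short path with distant ends to follow a single line for a long time.

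\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $M=c+1$, let $\Lambda$ be a sufficiently large multiple of $M$, and put
\[
q=\Lambda^{6M+11},\qquad d=q^{11},\qquad N=(2q)^d,\qquad R=q^dN.
\]
A \emph{lane} consists of a starting point $x\in\mathbb Z_q^d$ and a \emph{direction} $v\in\{\pm1,\dots,\pm q\}^d$, so there are $R$ lanes. Its \emph{position} at \emph{time} $j\in\{0,\dots,q\}$ is $x+[jv/q]$, where each coordinate is rounded towards zero. Its \emph{steps} $[(j+1)v/q]-[jv/q]$ lie in $\{0,\pm1\}^d$.

At each time, each position is occupied by $N$ lanes, one in each direction. Partition these lanes uniformly at random into sets of size $M$, independently for all times and positions. These sets are the vertices of $G$, so $n=(q+1)R/M$. Add an edge between consecutive vertices of each lane. Call the vertices at times $0$ and $q$ \emph{ports}, and turn the ports at each position into a clique.

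Give weight $1/3$ to each vertex at time $0$. Every ordered pair of positions is connected by the same number of lanes. So we can route the required flow along uniformly random lanes, using the cliques at both ends. The lanes contribute $1/3$ to the load, and the ends at most $2/3$. Hence $\phi(G)\ge R/(3M)$.

\step{Nearby lanes}
Call two lanes \emph{almost orthogonal} if every step of one has inner product at most $d/q^4$ in absolute value with every step of the other. Starting at the vertex of a given lane at a given time, explore along lanes to distance $q^2$, revealing the $M$-sets as they are reached. At most $r=M(2M)^{q^2+1}$ lanes are revealed. Given the past, each is uniform among at least $N/2$ lanes with distinct directions. For a uniformly random direction, the coordinates of any one step are independent and symmetric. So by Hoeffding's inequality, the probability that some revealed lane equals an earlier one, or is not almost orthogonal to an earlier one, is at most
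\[
2r^2\big(1/N+2q^2e^{-d/(2q^8)}\big)\le e^{-q}.
\]
Call the starting vertex \emph{exceptional} if this happens. With probability at least $1/2$, there are at most $2e^{-q}n$ exceptional vertices.

A path using no clique edges divides into \emph{runs}, which are maximal subpaths along one lane. The graph explored from a non-exceptional vertex is a tree in which each lane forms a single segment. So if such a path starts at a non-exceptional vertex and has length at most $q^2$, then its runs lie on pairwise almost orthogonal lanes.

\step{Dense sets of lanes}
Divide the times $1,\dots,q$ into $\Lambda^4$ \emph{windows} of $\ell=q/\Lambda^4$ consecutive times, and let $\rho=\Lambda^{-6}$. We claim that, with probability $1-o(1)$, for every window and every set $S$ of at least $\rho R$ lanes, some vertex in that window has all its $M$ lanes in $S$.

Fix $S$ and a time. At least $\rho q^d/2$ positions are each occupied by at least $\rho N/2$ lanes of $S$. At each of them, expose $\lfloor\rho N/(4M)\rfloor$ sets one by one, always starting from an unused lane of $S$. Each set lies inside $S$ with conditional probability at least $(\rho/4)^{M-1}$. So the probability that this never happens during a given window is at most $\exp(-\ell(\rho/4)^{M+1}R/M)\le e^{-R}$. There are at most $\Lambda^42^R$ choices of the window and $S$, which proves the claim. Fix $G$ satisfying the claim and the bound on exceptional vertices.

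\step{Excluding an expander}
Let $H$ be a cubic graph on $m=2\lceil R/\Lambda\rceil$ vertices whose spectral gap is at least an absolute positive constant. Suppose that $H$ is a minor of $G\bx K_c$. Being cubic, it then has a subdivision in $G\bx K_c$.

Measure distances between positions in the Euclidean metric of the torus $\mathbb Z_q^d$. This metric has diameter at most $q\sqrt d$, and it embeds in Euclidean space with bounded distortion by placing each coordinate on a circle. By Hoeffding's inequality, a ball of radius $q\sqrt d/5$ contains an $e^{-\Omega(d)}$ fraction of all positions, and hence $o(m)$ branch vertices. So the mean squared distance between two branch vertices is $\Omega(q^2d)$. By the spectral gap, the same holds for the mean over edges of $H$. Thus $\Omega(m)$ edges of $H$ have ends at distance $\Omega(q\sqrt d)$.

For each such edge, project the interior of its subdivided path to $G$ and shorten it to a path. These paths have congestion $c$, and their ends are still at distance $\Omega(q\sqrt d)$. In total they contain at most $cn=O(\Lambda qm)$ vertices and at most $2cR/M=O(\Lambda m)$ ports. Only $o(m)$ of them contain an exceptional vertex. So $\Omega(m)$ of them have length $O(\Lambda q)\le q^2$, contain $O(\Lambda)$ ports, and avoid the exceptional vertices.

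Consider one of these paths. Clique edges do not change the position, so some subpath without clique edges has ends at distance $\Omega(q\sqrt d/\Lambda)$. Let its runs have lengths $r_1,r_2,\dots$. Expanding the squared norm of the sum of its steps, and using almost orthogonality, gives
\[
\Omega(q^2d/\Lambda^2)\le d\sum_ir_i^2+q^4\cdot\frac d{q^4}\le O(\Lambda qd)\max_ir_i.
\]
Hence some run has length $\Omega(q/\Lambda^3)$, and so covers a whole window.

Choose one such lane and window for each of the $\Omega(m)$ paths. No choice is made more than $c$ times, so some window is chosen with $\Omega(m/(c\Lambda^4))\ge\rho R$ distinct lanes. By the claim, some vertex lies on $M=c+1$ of the paths, a contradiction.

Finally, $H$ has at most $4R/\Lambda\le12M\phi(G)/\Lambda$ edges, and $\log n\le q^{12}\le\Lambda^{276c}$. So for large $\Lambda$ the theorem holds with $\delta=1/300$.
\end{proof}

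\end{document}
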